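\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\tr}{tr}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\begin{document}

\title[Quantum critical behaviour of the SK model]{Quantum critical behaviour of the SK model\\ in a transverse field}
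\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Sherrington-Kirkpatrick model in a transverse field at zero temperature, as the coupling $J$ increases to the value $J_c$ where spin glass order sets in. We prove two critical laws predicted by Miller and Huse in 1993. At $J_c$ the imaginary-time autocorrelation is asymptotic to $A\tau^{-2}$. Below $J_c$ the local spectral function has a gap, which is asymptotic to $B\sqrt{\delta/\log(1/\delta)}$ with $\delta=J_c-J$. The crossover between the two regimes is given by an explicit Bessel function. One step of the proof is in the spirit of Gayrard's idea of freezing the Onsager term in the free energy functional. The maximiser of the resulting functional is analysed with random current inequalities, and the logarithm is traced to the marginal recurrence of a Cauchy-type random walk.
\end{abstract}

\maketitle

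\section{Introduction}

\subsection{Background, motivation and main result}

Let $X_i,Z_i$, $1\le i\le N$, be the Pauli matrices acting on the $i$th factor of $(\mathbb C^2)^{\otimes N}$. Let $W$ be a symmetric centred Gaussian matrix with $\E W_{ij}W_{kl}=(\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk})/N$. The quantum Sherrington-Kirkpatrick (SK) model with coupling $J>0$ has Hamiltonian
\begin{equation}\label{H}
H=-\frac J2\sum_{1\le i,j\le N}W_{ij}Z_iZ_j-\sum_{1\le i\le N}X_i .
\end{equation}
The transverse field serves as the unit of energy. Writing $\la\cdot\ra$ for the Gibbs state at inverse temperature $\beta$, we define the spin glass order parameter and the autocorrelation by
\[
\bar q_{N,\beta,J}=\frac1{N^2}\sum_{i,j}\E\la Z_iZ_j\ra^2,
\qquad
G_{N,\beta,J}(\tau)=\frac1N\sum_i\la e^{\tau H}Z_ie^{-\tau H}Z_i\ra,\quad 0\le\tau\le\beta .
\]

\begin{definition}\label{def}
A number $J_c$ is the \emph{critical coupling} if, for each $J\ne J_c$ and all sufficiently large $\beta$, one has $\lim_N\bar q_{N,\beta,J}=0$ when $J<J_c$ and $\liminf_N\bar q_{N,\beta,J}>0$ when $J>J_c$. A non-random even function $Q_J$ is the \emph{zero-temperature autocorrelation} if
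\begin{equation}\label{limit}
\lim_{\beta\to\infty}\limsup_{N\to\infty}\E\bigl|G_{N,\beta,J}(\tau)-Q_J(\tau)\bigr|=0\quad\text{for all }\tau\ge0 .
\end{equation}
The \emph{gap} is $\Delta(J)=-\lim_{\tau\to\infty}\tau^{-1}\log Q_J(\tau)$.
\end{definition}

Using replicas, Bray and Moore \cite{BM} reduced the paramagnetic phase of a mean-field quantum spin glass to a self-consistent problem for one spin. For \eqref{H} this problem has no known closed solution. Miller and Huse \cite{MH} studied it by a diagrammatic consistency argument. They predicted that $Q_{J_c}$ decays like $\tau^{-2}$, and that the gap closes with exponent $1/2$ and a logarithmic correction. Ye, Sachdev and Read \cite{YSR} found the same behaviour for quantum rotors with many components. Simulations, which place $1/J_c$ near $1.5$, did not at first agree on the decay: \cite{AR} favoured $\tau^{-1}$, while \cite{RG} supported $\tau^{-2}$.

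On the mathematical side, the free energy has a limit \cite{Cr}, which is given by a Parisi formula \cite{AB}, \cite{MW1}. There is no spin glass order if $\beta J<1$ \cite{LRRS}, and there is order if $\beta$ and $J$ are large \cite{LMRW}. The latter paper singles out the nature of the quantum critical point as an open problem. The works closest to ours are two recent papers of Manai and Warzel. In \cite{MW2} they study the phase boundary of a modified model, with a self-overlap correction. In \cite{MW3} they use correlation inequalities to show that \eqref{H} has no replica order when the transverse field is strong enough, so that a transition does take place. We know of no rigorous result on its critical exponents.

One step of our proof is in the spirit of an idea of Gayrard \cite{Ga} for the classical model. She replaces the Thouless-Anderson-Palmer functional by one in which the Onsager coefficient is frozen at a constant value. She then shows that a solution built by iteration gives the global maximum of this functional, with a Hessian in which the frozen coefficient simply shifts the interaction matrix. For \eqref{H} the Onsager coefficient becomes a kernel in imaginary time, and we freeze its total mass. Set
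\[
\Theta(x)=\int_x^\infty\sqrt{u^2-x^2}\,e^{-u}\,du,\qquad x\ge0 .
\]
Thus $\Theta(0)=1$, and $\Theta(x)/x$ is the modified Bessel function of the second kind of order one. Our main result is the following.

\begin{theorem}\label{main}
The critical coupling $J_c$ exists, and so do $Q_J$ and $\Delta(J)$ for all $J\le J_c$. There are constants $A,B\in(0,\infty)$ with the following properties.
\begin{enumerate}
\item[(i)] At the critical point, $\tau^2Q_{J_c}(\tau)\to A$ as $\tau\to\infty$.
\item[(ii)] The gap is positive for $J<J_c$ and, as $J\uparrow J_c$,
\[
\Delta(J)\sim B\sqrt{\frac{J_c-J}{|\log(J_c-J)|}} .
\]
\item[(iii)] If $\tau\to\infty$ and $J\to J_c$, $J\le J_c$, in such a way that $\Delta(J)\tau\to x\in[0,\infty)$, then $\tau^2Q_J(\tau)\to A\,\Theta(x)$.
\end{enumerate}
\end{theorem}

Here $\sim$ means that the ratio tends to one. Item (iii) says that, on the scale of the gap, the spectral measure of a spin approaches $A\sqrt{u^2-\Delta^2}\,du$ on $u\ge\Delta$.

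\subsection{Structure of the proof of Theorem \ref{main}}

Let $C(L)$ be the two-point function of a path $\xi:\R\to\{-1,1\}$ that flips at rate one and is weighted by $\exp(\frac12\iint L(s-t)\xi_s\xi_t\,ds\,dt)$. The precise definition is in Section \ref{S2}. The Bray-Moore equation reads $Q=C(J^2Q)$, and we solve it by the increasing iteration
\begin{equation}\label{iter}
Q^{(0)}=0,\qquad Q^{(n+1)}=C\bigl(J^2Q^{(n)}\bigr),\qquad Q_J=\lim_{n\to\infty}Q^{(n)} .
\end{equation}
From now on $Q_J$ denotes this function, and we put
\begin{equation}\label{Jc}
\chi(J)=\int_\R Q_J,\qquad \kappa(J)=1-J\chi(J),\qquad J_c=\sup\{J:\kappa(J)>0\}.
\end{equation}
We will see that $1/2\le J_c\le1$ and $\kappa(J_c)=0$. For even $f$ we write $\wh f(\omega)=\int f(\tau)\cos(\omega\tau)\,d\tau$. A preliminary step ties these objects to the system of $N$ spins.

\begin{proposition}\label{ident}
The number $J_c$ in \eqref{Jc} is the critical coupling, and \eqref{limit} holds for $J<J_c$. For $J\le J_c$ there is a probability measure $\rho_J$ on $(0,\infty)$ such that $Q_J(\tau)=\int e^{-u|\tau|}\rho_J(du)$. The continuation $\wh Q_J(\omega)=\int\frac{2u}{u^2+\omega^2}\rho_J(du)$ satisfies
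\begin{equation}\label{disc}
|J\wh Q_J(\omega)|\le1\quad\text{for }\Re\omega>0 .
\end{equation}
\end{proposition}

It is here that the Onsager term is frozen. The replica symmetric bound is a supremum over the self-overlap of an infimum over the replica overlap. If the total mass of the Onsager kernel is held at its marginal value whenever the replica overlap is non-zero, the bound becomes a plain maximum. We show that the iterative solution is its only maximiser.

In \cite{Ga} the Hessian is the interaction matrix minus a diagonal term, which is the sum of an inverse one-spin susceptibility and the frozen Onsager coefficient. Its counterpart at zero magnetisation and frequency $\omega$ is $JW-\Sigma_J(\omega)$, where
\begin{equation}\label{square}
\Sigma_J=\frac1{\wh Q_J}+J^2\wh Q_J=2J+\frac{(1-J\wh Q_J)^2}{\wh Q_J}.
\end{equation}
The spectrum of $JW$ ends at $2J$, so the margin of concavity is a perfect square. The argument of \cite{MH} rests on the premise that $\Sigma_J$ remains quadratic at $\omega=0$ although $\wh Q_J$ becomes singular. We prove this premise and obtain the next theorem.

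\begin{theorem}\label{hess}
There is $b\in(0,\infty)$ such that, for real $\omega\ne0$ and $J\le J_c$,
\begin{equation}\label{sqrt}
1-J\wh Q_J(\omega)\sim\sqrt{\kappa(J)^2+b^2\omega^2}\quad\text{as }(\omega,J)\to(0,J_c).
\end{equation}
Moreover $\Delta(J)>0$ for $J<J_c$, and $\kappa(J)\sim b\Delta(J)$ as $J\uparrow J_c$.
\end{theorem}

It remains to find how $\kappa$ depends on $J$. The linearised Bray-Moore equation describes a random walk with Cauchy-like steps that is killed near the origin. The derivative of $\kappa^2$ is, up to a constant, the probability that this walk escapes to distance $1/\kappa$. This accounts for the logarithm.

\begin{theorem}\label{log}
As $J\uparrow J_c$, the ratio $\kappa(J)^2|\log\kappa(J)|/(J_c-J)$ converges to a limit in $(0,\infty)$.
\end{theorem}

\subsection{Comments on the scope of the result}

The limit $N\to\infty$ is taken before $\beta\to\infty$. Accordingly $\Delta(J)=\inf\operatorname{supp}\rho_J$ is the threshold of the local spectral function in infinite volume, and we make no claim about the lowest excitation of $H$ at finite $N$. We approach $J_c$ from the paramagnetic side only. The prediction of \cite{AM} that the whole glass phase is gapless is not addressed.

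Section \ref{S2} collects correlation inequalities and Section \ref{S3} studies the iteration \eqref{iter}. Sections \ref{S4} and \ref{S5} prove Proposition \ref{ident}. The critical analysis is carried out in Sections \ref{S6} and \ref{S7}, which prove Theorems \ref{hess} and \ref{log}. Theorem \ref{main}, including \eqref{limit} at $J_c$, is deduced in Section \ref{S8}. The letter $c$ stands for positive constants that may change from line to line, and $(\cdot,\cdot)$ is the $L^2$ pairing.

\section{Preparatory tools: correlation inequalities}\label{S2}

\subsection{The one-spin model}

Let $\T=\R/\beta\mathbb Z$, identified with $(-\beta/2,\beta/2]$ when convenient. A \emph{kernel} is an even, non-negative, locally integrable function on $\R$ or $\T$. Let $\nu$ be the law of a stationary $\pm1$ path flipping at rate one, either on a bounded interval, or on $\T$, where it is conditioned to be periodic. For a kernel $L$ and $h\in\R$, define the probability measure
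\begin{equation}\label{mu}
\mu_{L,h}(d\xi)\propto\exp\Bigl(\frac12\iint L(s-t)\xi_s\xi_t\,ds\,dt+h\int\xi_t\,dt\Bigr)\nu(d\xi).
\end{equation}
On $\T$ we write $e^{\beta\Lambda(L,h)}$ for the normalising constant and $D(L,h)(\tau)$ for the covariance of $\xi_0$ and $\xi_\tau$, and we set $C_\beta(L)=D(L,0)$.

The measure \eqref{mu} is the limit of finite Ising ferromagnets on a grid of mesh $\eps\to0$. Neighbouring sites are joined by a bond of strength $k_\eps$, where $e^{-2k_\eps}=\tanh\eps$. Each pair of sites is joined by a further bond, whose strength is the integral of $L$ over the two cells. Griffiths' inequalities therefore apply. They give $D\ge0$. They also show that at $h=0$ all correlations increase with $L$ and with the interval, and are larger on $\T$ than on an arc of $\T$.

Correlations on $\R$ are defined, at $h=0$, as increasing limits over intervals, and $C(L)$ is the two-point function. Since increasing limits commute, correlations are continuous along increasing sequences of kernels. We have $1\ge C(L)(\tau)\ge C(0)(\tau)=e^{-2|\tau|}$. As $|\xi_s-\xi_t|=1-\xi_s\xi_t$, it follows that $C(L)$ is $2$-Lipschitz. The same bounds hold for $C_\beta(L)$.

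At $h=0$, an even correlation lies between zero and the sum over pairings of products of two-point functions \cite{Le}, \cite{Ne}. Expanding the exponential gives, on $\T$,
\begin{equation}\label{subg}
\mu_{L,0}\bigl(e^{(f,\xi)}\bigr)\le\exp\bigl(\tfrac12\|C_\beta(L)\|_1\|f\|_2^2\bigr).
\end{equation}

We also use random currents \cite{Ai}. A current $n$ on a finite ferromagnet with bonds $K_e$ has weight $\prod_eK_e^{n_e}/n_e!$, and $\partial n$ is its set of odd vertices. Let $m$ be a second current, on a subgraph $\mathsf G_0$. Call a bond open if $n+m$ is positive on it. The switching lemma \cite[Lemma 2.2]{ADS} concerns weighted sums of a function of $n+m$. It states that the constraints $\partial n=I$, $\partial m=\{x\}\triangle\{y\}$ may be replaced by $\partial n=I\triangle\{x\}\triangle\{y\}$, $\partial m=\emptyset$, together with the condition that open bonds of $\mathsf G_0$ join $x$ to $y$.

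\subsection{A comparison inequality}

The next lemma is a variant of the Simon-Lieb inequality \cite{Si}, \cite{Li} and of Graham's version of it in a field \cite{Gr}.

\begin{lemma}\label{simon}
(i) For kernels $L,L_0$ on $\T$ and $h\in\R$,
\begin{equation}\label{SL}
D(L,h)\le C_\beta(L_0)+C_\beta(L_0)*(L-L_0)_+*D(L,h).
\end{equation}
At $h=0$ the same inequality holds on $\R$.

(ii) If $L$ has compact support and $C(L)\in L^1(\R)$, then $\int_\T(C_\beta(L)-C(L))_+\to0$ as $\beta\to\infty$.
\end{lemma}

\begin{proof}
Consider a finite ferromagnet $\mathsf G$ at zero field, obtained from $\mathsf G_0$ by adding bonds $E_{uv}$. Let $C$ and $C^0$ be their two-point functions. By switching, $C_{xy}-C^0_{xy}$ is the normalised weight of the pairs with $\partial n=\{x,y\}$, $\partial m=\emptyset$ in which the open $\mathsf G_0$-cluster of $x$ misses $y$. By parity, some added bond $uv$ with $u$ in this cluster carries an odd value of $n$. Summing over the odd values on this bond gives $\tanh E_{uv}$ times the sum over the even values. After this change of parity we switch the pair $x,u$ and obtain
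\begin{equation}\label{SLd}
C_{xy}\le C^0_{xy}+\sum_{u,v}C^0_{xu}\tanh(E_{uv})\,C_{vy}.
\end{equation}

Now add a field, which we may take to be positive, and represent it by a ghost vertex. By switching, the covariance of the spins at $x$ and $y$ is the normalised weight of the pairs of currents with sources $\{x\}\triangle\{y\}$ and $\emptyset$ in which $x$ is not joined to the ghost. Condition on the set $I$ of vertices not joined to the ghost. The covariance becomes $\sum_I\pi(I)C^I_{xy}$. Here $\pi$ is the law of $I$ for two sourceless currents, and $C^I$ is the zero-field two-point function on $I$, extended by zero. Apply \eqref{SLd} on $I$, bound the factors $C^{0,I}$ by $C^0$, and average over $\pi$. In the limit $\eps\to0$ this gives \eqref{SL} with $L\wedge L_0$ in place of $L_0$, which suffices by monotonicity.

For (ii), apply \eqref{SLd} at $x=0$, the added bonds being those that pass over the point $\beta/2$. The sum of their hyperbolic tangents is bounded uniformly in $\eps$ and $\beta$, and their removal leaves an interval. If $L$ has range $r$, we get
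\[
\|(C_\beta(L)-C(L))_+\|_1\le c\,\|C_\beta(L)\|_1\sup_{|u|\ge\beta/2-r}C(L)(u).
\]
The supremum tends to zero because $C(L)$ is integrable and Lipschitz. Also $\|C_\beta(L)\|_1$ is at most $\|C(L)\|_1$ plus the left-hand side. The claim follows.
\end{proof}

Put $E=(L-L_0)_+$ and $C_0=C(L_0)$. If $\|C_0\|_1\|E\|_1<1$, we may iterate \eqref{SL}, since $C(L)\le1$. This gives
\begin{equation}\label{series}
C(L)\le C_0+\sum_{k\ge1}(C_0*E)^{*k}*C_0 ,
\end{equation}
and likewise on $\T$.

\subsection{The derivative of the two-point function}

On $\R$, let $u_4$ be the fourth cumulant of $\xi$. Set $M_L=C(L)*C(L)$ and
\begin{align*}
U_L(\tau,\tau')&=-\frac12\int u_4(0,\tau,s,s+\tau')\,ds,\\
V_L(\tau,\tau')&=\frac12\int\operatorname{Cov}(\xi_0\xi_\tau,\xi_s\xi_{s+\tau'})\,ds
=\frac{M_L(\tau-\tau')+M_L(\tau+\tau')}2-U_L(\tau,\tau').
\end{align*}
Both functions are symmetric, and even in each variable. We also view them as integral operators on even functions, so that $V_Lf=M_L*f-U_Lf$.

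\begin{lemma}\label{tree}
Let $L$ and $C(L)$ be integrable. Then $V_L\ge0$, $U_L$ is positive near $(0,0)$, and
\begin{equation}\label{rankone}
0\le U_L(\tau,\tau')\le e^8M_L(\tau)M_L(\tau').
\end{equation}
Moreover, for a kernel $L_0\le L$ and for $L^r=L\ind_{[-r,r]}$,
\begin{align}
C(L)-C(L_0)&=\int_0^1V_{L_0+t(L-L_0)}(L-L_0)\,dt,\label{der1}\\
C(L^r)(\tau)&=e^{-2|\tau|}+2\int_0^rL(s)V_{L^s}(\tau,s)\,ds.\label{der2}
\end{align}
\end{lemma}

\begin{proof}
Griffiths' inequality gives $V_L\ge0$, and Lebowitz' inequality gives $u_4\le0$. For four points in an interval of length $1/4$ we have $u_4\le1-3e^{-1}<0$, so $U_L$ is positive near $(0,0)$. On a bounded interval, the analogues of \eqref{der1} and \eqref{der2} follow by differentiating \eqref{mu}. They pass to $\R$ by dominated convergence, since each covariance lies between zero and a sum of two products of $C(L)$.

For the upper bound in \eqref{rankone} we need a form of Aizenman's tree bound that is uniform in the mesh. Let $\mathcal C_{12}$ be the open cluster of $x_1$ for two independent currents with sources $\{x_1\}\triangle\{x_2\}$ and $\emptyset$. Let $\mathcal C_{34}$ be defined similarly and independently. Then \cite{Ai}, \cite[Section 3 and Appendix A]{ADC}
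\[
|u_4(x_1,\dots,x_4)|\le2C_{x_1x_2}C_{x_3x_4}\,\mathbb P(\mathcal C_{12}\cap\mathcal C_{34}\ne\emptyset),
\qquad
\mathbb P(x\in\mathcal C_{12})=\frac{C_{x_1x}C_{xx_2}}{C_{x_1x_2}} .
\]
Given the parities of the two currents, the bonds are independent. A bond of strength $k_\eps$ is closed with probability at most $\cosh^{-2}k_\eps\le4\eps$. Let $I$ be a unit interval and $x\in I$. If $\mathcal C_{12}$ meets $I$ and all such bonds in $I$ are open, then $x\in\mathcal C_{12}$. Both events are increasing, so Harris' inequality gives
\[
\mathbb P(\mathcal C_{12}\cap I\ne\emptyset)\le(e^4+o(1))\,\mathbb P(x\in\mathcal C_{12}).
\]
Two intersecting clusters meet a common interval in a partition into unit intervals. Summing over these intervals and averaging over $x\in I$, we find in the limit that
\[
|u_4(x_1,\dots,x_4)|\le2e^8\int\prod_{j=1}^4C(L)(x_j-x)\,dx .
\]
Integration over $s$ yields \eqref{rankone}.
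\end{proof}

\section{Iterative solutions of the Bray-Moore equation}\label{S3}

By monotonicity, $Q_J$ is the smallest kernel solving $Q=C(J^2Q)$. It is non-decreasing and left-continuous in $J$. Let $Q_{J,\beta}$ be defined in the same way on $\T$. For a kernel $f$ and $a\ge0$ put $[f]_a=\int f(\tau)e^{a\tau}d\tau=\wh f(ia)$. This quantity increases with $a$ and is multiplicative under convolution.

\begin{lemma}\label{pert}
Let $K_0$ be a kernel, $C_0=C(J^2K_0)$ and $0<\gamma<1$. Suppose that $J[C_0]_a\le1-\gamma$ and that $\eps=[(C_0-K_0)_+]_a\le\gamma^2/J$. Then $[(Q_J-K_0)_+]_a\le\eps/\gamma$. The same holds on $\T$ with $a=0$.
\end{lemma}

\begin{proof}
Let $e_n=[(Q^{(n)}-K_0)_+]_a$, so that $e_0=0$. If $e_n\le\eps/\gamma$, then $Je_n\le\gamma$, and \eqref{series} gives
\[
e_{n+1}\le\eps+\frac{(1-\gamma)^2e_n}{1-(1-\gamma)\gamma}\le\eps+(1-\gamma)e_n\le\eps/\gamma .\qedhere
\]
\end{proof}

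\begin{proposition}\label{basic}
(i) We have $1/2\le J_c\le1$, and $\kappa(J)\downarrow\kappa(J_c)=0$ as $J\uparrow J_c$.

(ii) If $J<J_c$, then $\int_\T|Q_{J,\beta}-Q_J|\to0$ and $Q_{J,\beta}\to Q_J$ pointwise as $\beta\to\infty$.

(iii) If $J>J_c$, then $J\int_\T Q_{J,\beta}>1$ for all large $\beta$.
\end{proposition}

\begin{proof}
(i) Since $\chi\ge1$, we have $J_c\le1$. By \eqref{series} with $L_0=0$, $\int Q^{(n+1)}\le(1-J^2\int Q^{(n)})^{-1}$ as long as the bracket is positive. So $\chi(J)\le2$ for $J\le1/2$, and $J_c\ge1/2$. Suppose that $\kappa(J)>0$ and that $J'$ is slightly larger than $J$. Lemma \ref{pert} at $J'$, with $K_0=(J/J')^2Q_J$ and $a=0$, gives $\chi(J')\le\chi(J)+O(J'-J)$. Hence $\{\kappa>0\}$ is open. Together with left-continuity this proves (i).

For (ii) and (iii), compare $\T$ with a fixed arc and then let the arc grow. By induction on $n$, this gives $\liminf_\beta Q_{J,\beta}\ge Q^{(n)}$ pointwise for every $n$. Thus $\liminf_\beta Q_{J,\beta}\ge Q_J$. Item (iii) follows from Fatou's lemma, since $J\chi(J)\ge J/J_c>1$.

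For (ii), apply Lemma \ref{pert} on $\T$ with $K_0=Q_J\ind_{[-r,r]}$ and $\gamma=\kappa(J)/2$. Since $C(J^2K_0)\le Q_J$, Lemma \ref{simon}(ii) shows that the hypotheses hold for large $r$ and then large $\beta$, with $\eps\le\int_{|\tau|>r}Q_J+o(1)$. Hence $\int_\T(Q_{J,\beta}-Q_J)_+\to0$. With the lower bound this gives convergence in $L^1$, and the Lipschitz bound makes it pointwise.
\end{proof}

\section{Limit points of the self-overlap}\label{S4}

\subsection{Main result}

Fix $\beta$ and $J$. By the Feynman-Kac formula (see \cite{LRRS}), $\operatorname{Tr}e^{-\beta H}=(2\cosh\beta)^N\ZZ_N$, where
\[
\ZZ_N=\int e^{Y(\sigma)}\nu^{\otimes N}(d\sigma),\qquad Y(\sigma)=\frac J2\int_\T\sigma(t)\cdot W\sigma(t)\,dt .
\]
We keep the notation $\la\cdot\ra$ for the Gibbs measure on paths and for its products. For two replicas $\sigma,\sigma'$ set
\[
R(s,t)=N^{-1}\sigma(s)\cdot\sigma'(t),\qquad S_N(s,t)=N^{-1}\sigma(s)\cdot\sigma(t).
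\]
These are elements of $\HH=L^2(\T^2)$, with norm $\|\cdot\|$, and we also view them as operators on $L^2(\T)$. An even function $K$ on $\T$ is identified with $K(s-t)\in\HH$. We have
\[
\E Y(\sigma)Y(\sigma')=\tfrac12NJ^2\|R\|^2,\qquad \E\la\|R\|^2\ra=\beta^2\bar q_{N,\beta,J},\qquad \la S_N\ra=G_{N,\beta,J}.
\]

For $u\ge0$ and $0\le t\le\beta$ let $k_u(t)=\cosh(u(\beta/2-t))/\cosh(u\beta/2)$. Expanding in eigenvectors of $H$ shows that, for $a\in\R^N$,
\begin{equation}\label{leh}
\la(a\cdot\sigma(0))(a\cdot\sigma(t))\ra=\int_{[0,\infty)}k_u(t)\,\rho_a(du)
\end{equation}
with a positive measure $\rho_a$. This function of $t$ is convex, and its slope at $0$ is $-2\sum_ia_i^2\la X_i\ra$. Therefore $G_{N,\beta,J}$ is $2$-Lipschitz, and for any matrix of couplings
\begin{equation}\label{incr}
\la(a\cdot\sigma(s)-a\cdot\sigma(t))^2\ra\le4|s-t|\,|a|^2 .
\end{equation}
Taking for $a$ a coordinate vector, we see that under $\E\la\cdot\ra$ the pair $(S_N,\sigma_1)$ is tight in $\HH\times L^2(\T)$. Taking $a=\sigma'(t')/N$, and then exchanging the replicas, we see that $R$ is within $O(N^{-1/2})$ of its average over $\T^2$ in mean square. A related double commutator bound is the basis of \cite{LMRW}.

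\begin{proposition}\label{struct}
Let $S$ be the limit in law of $S_N$ along a subsequence. Almost surely, the following hold.
\begin{enumerate}
\item[(i)] $S$ is a function of $t-s$, of the form $q_0+\int_{(0,\infty)}k_u\,\rho(du)$, where $q_0\ge0$ and $\rho$ is a positive measure of mass at most $1-q_0$.
\item[(ii)] $J\int_\T(S-q_0)\le1$. If $S$ is non-random, then also $|J\chi_S(\omega)|\le1$ for $\Re\omega>0$, where
\[
\chi_S(\omega)=\int\frac{2u\tanh(\beta u/2)}{u^2+\omega^2}\,\rho(du).
\]
\item[(iii)] If $\bar q_{N,\beta,J}\to0$ along the subsequence, then $S=C_\beta(J^2S)$ and $J\int_\T S\le1$.
\end{enumerate}
\end{proposition}

Item (ii) plays the role that Plefka's condition \cite{Pl} has in the classical model.

\subsection{Proof of Proposition \ref{struct}}

Let $T_\theta$ denote rotation of time by $\theta$. We pass to a further subsequence along which $(S_N,\sigma_1)$ converges in law to $(S,\xi)$.

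\step{Step 1: a cavity equation.}
Let $\la\cdot\ra_\circ$ be the Gibbs measure with spin $1$ removed. Let $S^\circ$ and $R^\circ$ be the overlaps with the term $i=1$ omitted. For bounded continuous $F$ and $f$,
\[
\bigl\la F(S^\circ)f(\sigma_1)e^{-J^2(\sigma_1,S^\circ\sigma_1)/2}\bigr\ra=\mathcal N/\mathcal D .
\]
Here $\mathcal D=\la\int e^{(\eta,\xi)}\nu(d\xi)\ra_\circ$ with $\eta=J\sum_{j\ge2}W_{1j}\sigma_j$, and $\mathcal N$ is the same expression with the observable inserted. By Jensen's inequality $\mathcal D\ge1$. Integrating over the $W_{1j}$ gives
\[
\E\mathcal N^2\le\|F\|_\infty^2\,\E\Bigl\la\Bigl|\iint f(\xi)f(\xi')e^{J^2(\xi,R^\circ\xi')}\nu(d\xi)\nu(d\xi')\Bigr|\Bigr\ra_\circ .
\]
If $f=f_0-f_0\circ T_\theta$, the double integral vanishes whenever $R^\circ$ is a constant. By \eqref{incr}, $\E\mathcal N^2\to0$. Hence the finite measure
\[
\nu_S(d\xi)=e^{-J^2(\xi,S\xi)/2}\,\mathbb P(d\xi\mid S)
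\]
is almost surely rotation invariant. By symmetry between sites, $\E[\xi\otimes\xi\mid S]=S$. This means that
\begin{equation}\label{cav}
S=\Psi(S),\qquad\text{where}\quad\Psi(S')=\int\xi\otimes\xi\;e^{J^2(\xi,S'\xi)/2}\,\nu_S(d\xi).
\end{equation}

Suppose that $\bar q_{N,\beta,J}\to0$. Under $\la\cdot\ra$, the last $N-1$ paths have density at least $1/\mathcal D$ with respect to $\la\cdot\ra_\circ$, and $\E\mathcal D\le e^{J^2\beta^2/2}$. So $\E\la\|R^\circ\|^2\ra_\circ\to0$. The argument above then applies to every $f$ with $\nu(f)=0$, and $\nu_S$ is a multiple of $\nu$. Once (i) is known, this gives the first claim of (iii).

\step{Step 2: analyticity.}
Fix a realisation of $S$. The map $\Psi$ is holomorphic on the complexification of $\HH$ and commutes with rotations. Its derivative $\Psi'(S)$ is of trace class. Let $\Pi$ project onto trigonometric polynomials of a degree so high that $(1-\Pi)\Psi'(S)$ has norm less than one. By the implicit function theorem there is a holomorphic map $\varphi$ such that every fixed point $S'$ of $\Psi$ near $S$ satisfies $S'=\Pi S'+\varphi(\Pi S')$. This applies to $S'=T_\theta S$ for small $\theta$, and $\Pi T_\theta S$ is entire in $\theta$. So $S$ belongs to the Borel subspace $\HH_{\rm an}$ of vectors for which $\theta\mapsto T_\theta S$ is real analytic.

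Restriction to the square $(0,\beta/2)^2$ is injective on $\HH_{\rm an}$. Indeed, if an element vanishes on this square, analyticity makes it vanish on every rotated square, and these cover $\T^2$ up to a null set. By the Lusin-Souslin theorem, an element of $\HH_{\rm an}$ is a Borel function of its restriction.

\step{Step 3: proof of (i).}
Let $\vartheta$ be the reflection $t\mapsto-t$. Given $\sigma(0)$ and $\sigma(\beta/2)$, the restrictions of $\sigma$ and $\vartheta\sigma$ to $(0,\beta/2)$ are independent and identically distributed under $\la\cdot\ra$. Let $F$ be a bounded continuous function of the restriction to $(0,\beta/2)^2$, and let $g\in L^2(\T)$ be supported in $(0,\beta/2)$. In the limit we get
\begin{equation}\label{rp}
\E\bigl[F(S)F(\vartheta S)\bigr]\ge0,\qquad \E\bigl[F(S)F(\vartheta S)(g,S\vartheta g)\bigr]\ge0 .
\end{equation}
By density in $L^2$ and by Step 2, these inequalities hold for every bounded Borel function $F$ of the whole of $S$.

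Taking $F$ odd under $\vartheta$ in the first inequality shows that $S=\vartheta S$ almost surely. The same is true for reflections about a countable dense set of points. So $S$ is an even function of $t-s$. It is bounded by one and has non-negative Fourier coefficients, so it has a continuous version.

The second inequality now shows that $S(s+t)$ is almost surely a positive semidefinite kernel on $(0,\beta/2)$. By Widder's theorem \cite{Wi}, a continuous function with this property is, on $(0,\beta)$, the two-sided Laplace transform of a positive measure. Averaging $S(t)$ and $S(\beta-t)$ gives (i).

\step{Step 4: proof of (ii) and (iii).}
Define Chebyshev polynomials by $p_{-1}=0$, $p_0=1$ and $p_{\ell+1}(\lambda)=\lambda p_\ell(\lambda)-p_{\ell-1}(\lambda)$. They satisfy $\max_{[-2,2]}|p_\ell|=\ell+1$. The average of $(p_\ell(\lambda)-p_\ell(\lambda'))/(\lambda-\lambda')$ over the semicircle law of $\lambda'$ is $p_{\ell-1}(\lambda)$. Recall also that $\|W\|_{\rm op}\to2$ in every $L^p$.

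Let $\omega_k=2\pi k/\beta$ with $k\ge1$, and put
\[
e(t)=\sqrt{2/\beta}\cos(\omega_kt),\qquad x=\int e(t)\sigma(t)\,dt,\qquad y_\ell=N^{-1}x\cdot p_\ell(W)x .
\]
In $N^{-1}\E\la y_0^n\,x\cdot Wp_\ell(W)x\ra$ we integrate by parts in the first factor $W$. Differentiating $p_\ell(W)$ gives $\E\la y_0^ny_{\ell-1}\ra+o(1)$, by the semicircle law. Differentiating the Gibbs weights gives
\[
J\,\E\Bigl\la y_0^n\int\Bigl[(S_Ne)(t)\,\frac{\sigma(t)\cdot p_\ell(W)x}N-(R^{\mathsf T}e)(t)\,\frac{\sigma'(t)\cdot p_\ell(W)x}N\Bigr]dt\Bigr\ra .
\]
Both fractions are bounded by $\sqrt\beta\,\|p_\ell(W)\|_{\rm op}$. By (i), $S_Ne-y_0e\to0$ in probability. Since $\int e=0$ and $R$ is nearly constant, $R^{\mathsf T}e\to0$ as well. Thus $\E\la y_0^ny_{\ell+1}\ra=J\,\E\la y_0^{n+1}y_\ell\ra+o(1)$. Now $y_0$ converges in law to $\wh S(\omega_k)=\chi_S(\omega_k)$, so induction gives
\begin{equation}\label{cheb}
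\E\la y_\ell\ra\to J^\ell\,\E\,\chi_S(\omega_k)^{\ell+1}.
\end{equation}

For $\Re\omega>0$ we have $|u^2+\omega^2|\ge u\,\Re\omega$, whence $|\chi_S(\omega)|\le2/\Re\omega$. Apply \eqref{leh} to the normalised eigenvectors of $W$, whose measures $\rho_a$ have total mass $N$. This shows that $\E\la y_\ell\ra$ is the value at $\omega_k$ of a function that does not depend on $k$, is holomorphic in $\Re\omega>0$, and is bounded by $2\E\|p_\ell(W)\|_{\rm op}/\Re\omega$. By Montel's theorem these functions have a limit point. By \eqref{cheb} it agrees with $J^\ell\E\chi_S^{\ell+1}$ at every $\omega_k$. A bounded holomorphic function on a right half-plane that vanishes at all the $\omega_k$ is zero, by the Blaschke condition. Consequently
\[
\bigl|\E(J\chi_S(\omega))^{\ell+1}\bigr|\le2J(\ell+1)/\Re\omega\quad\text{for all }\ell .
\]
Let $\ell\to\infty$. For real $\omega$ we get $J\chi_S(\omega)\le1$ almost surely, and $\chi_S(\omega)\uparrow\int(S-q_0)$ as $\omega\downarrow0$. If $S$ is non-random, we get the bound for complex $\omega$ too. This proves (ii).

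Under the hypothesis of (iii), $R\to0$, so the integration by parts is also valid for $e=\beta^{-1/2}$. It gives $J^\ell\E(\int S)^{\ell+1}\le\beta(\ell+1)$ for all $\ell$, and hence $J\int S\le1$. \qed

\section{The functional with frozen Onsager term}\label{S5}

\subsection{Main results}

Let $z$ be a standard Gaussian variable. For a kernel $K\in L^2(\T)$ and $q\ge0$ set
\[
\FF_J(K,q)=\E\,\Lambda(J^2K,J\sqrt q\,z)-\frac{J^2}4\int_\T K^2-\frac{J^2}2\,q\int_\T K .
\]
This is the replica symmetric functional with self-overlap $K+q$, replica overlap $q$ and Onsager kernel $J^2K$. We freeze the mass of the Onsager kernel by restricting $\FF_J$ to
\[
\KK_J=\Bigl\{(K,q):\ J\int K\le1,\ \text{with equality if }q>0\Bigr\}.
\]
By Proposition \ref{struct}, every limit point $S$ at coupling $J$, or at a larger coupling, can almost surely be written as $K+q$ with $(K,q)\in\KK_J$. It suffices to take $q=\beta^{-1}(\int S-1/J)_+$, which is at most $q_0$.

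Let $\Phi(J)=\liminf_N(\beta N)^{-1}\E\log\ZZ_N$. It is non-decreasing in $J>0$, because $\E\log\ZZ_N$ is even and convex in $J$.

\begin{lemma}\label{guerra}
If $K+q$ lies in the support of a limit law of $S_N$, then $\FF_J(K,q)\ge\Phi(J)$.
\end{lemma}

In the next two lemmata we assume that $\beta\ge1$, and that $Q_*=Q_{J,\beta}$ satisfies $\kappa_*=1-J\int Q_*>0$.

\begin{lemma}\label{max}
The only maximiser of $\FF_J$ on $\KK_J$ is $(Q_*,0)$. Moreover, let $g$ be even and bounded with $\|g\|_1\le1$, and let $0<\eta\le1/2$. Then for all $(K,q)\in\KK_J$,
\begin{equation}\label{stab}
\Bigl|\int g\,(K+q-Q_*)\Bigr|\le\frac{4\eta\|g\|_\infty}J+10\sqrt{\frac\eta J}+\frac{2\bigl(\FF_J(Q_*,0)-\FF_J(K,q)\bigr)}{J\eta\kappa_*}.
\end{equation}
\end{lemma}

\begin{lemma}\label{second}
We have $\Phi(J)\ge\FF_J(Q_*,0)$. If $S_N\to Q_*$ in probability, then $\bar q_{N,\beta,J}\to0$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{ident}]
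Let $J<J_c$ and let $\beta$ be large. By Proposition \ref{basic}(ii), $\kappa_*>0$. The three lemmata show that every limit point $S$ equals $Q_*$, and then that $\bar q_{N,\beta,J}\to0$. Since $G_{N,\beta,J}=\la S_N\ra$ is $2$-Lipschitz, \eqref{limit} follows from Proposition \ref{basic}(ii).

Let $J>J_c$. If $\liminf_N\bar q_{N,\beta,J}=0$, Proposition \ref{struct}(iii) gives a kernel $S=C_\beta(J^2S)$ with $J\int S\le1$. By minimality $S\ge Q_{J,\beta}$. For large $\beta$ this contradicts Proposition \ref{basic}(iii). Hence $J_c$ is the critical coupling.

For $J<J_c$ and large $\beta$, Proposition \ref{struct} applies to the non-random limit $Q_{J,\beta}$. Thus $Q_{J,\beta}=\int k_u\,d\rho_\beta$ for a probability measure $\rho_\beta$ on $[0,\infty)$. As $\beta\to\infty$, $k_u(t)-e^{-ut}\to0$ uniformly in $u$. So the Laplace transform of $\rho_\beta$ tends to $Q_J$, and $\rho_\beta$ converges weakly to a probability measure $\rho_J$. It has no atom at zero, because $Q_J$ is integrable. Since also $u\tanh(\beta u/2)-u\to0$ uniformly, Proposition \ref{struct}(ii) gives \eqref{disc}. The case $J=J_c$ follows by letting $J\uparrow J_c$.
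\end{proof}

\subsection{Proofs of the lemmata}

\begin{proof}[Proof of Lemma \ref{guerra}]
We use Guerra's interpolation \cite{Gu}. Restrict the paths to $\|S_N-K-q\|<\eps$. With independent standard Gaussian variables $z_i$, replace $Y$ by
\[
\sqrt t\,Y+J\sqrt{(1-t)q}\,\sum_iz_i\int\sigma_i+(1-t)\frac{NJ^2}2(K,S_N).
\]
The $t$-derivative of $N^{-1}$ times the expected logarithm of the partition function is the mean of
\[
\frac{J^2}4\bigl(\|S_N-q\|^2-\|R-q\|^2\bigr)-\frac{J^2}2(K,S_N).
\]
This is at most $-\frac{J^2}4\|K\|^2-\frac{J^2}2(K,q)+O(\eps)$. At $t=0$ we drop the restriction. The expected logarithm of the restricted $\ZZ_N$ is therefore at most $\beta N(\FF_J(K,q)+O(\eps))$. Suppose that $\FF_J(K,q)<\Phi(J)$. For small $\eps$, Gaussian concentration of the two logarithms then shows that the Gibbs weight of the ball tends to zero. So $K+q$ is not in the support.
\end{proof}

\begin{proof}[Proof of Lemma \ref{max}]
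Allow $0\le\eta\le1/2$, and put $\eps=\eta\kappa_*/J$. We maximise
\begin{equation}\label{tilt}
\FF_J(K,q)+\frac{J^2\eps}2\int g\,(K+q)
\end{equation}
over $\KK_J$. This set is weakly closed in $L^2\times\R$, and \eqref{tilt} is weakly upper semicontinuous. On $\KK_J$ we have $\FF_J\le\frac J2+J\sqrt q-\frac{J^2}4\int K^2-\frac J2q$. Since $J\eps\le1/2$, a maximiser $(K,q)$ exists.

Let $D=\E D(J^2K,J\sqrt q\,z)$, and let $m$ be the mean of $\xi_0$ under $\mu_{J^2K,J\sqrt qz}$. Up to the factor $J^2/2$, the derivatives of \eqref{tilt} in $K$ and in $q$ are
\[
D+\eps g-K+\E m^2-q\qquad\text{and}\qquad\int(D+\eps g-K).
\]
Varying $K$ gives $K=(D+\eps g+\lambda)_+$ for some constant $\lambda$. There are three cases.
\begin{itemize}
\item If $J\int K<1$, then $q=0$, $m=0$ and $\lambda=0$.
\item If $J\int K=1$ and $q=0$, then $\lambda\le0$, because the mass of $K$ may be decreased. Also $\int(D+\eps g)\le\int K$, because $q$ may be increased.
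\item If $q>0$, then $\int(D+\eps g)=\int K$, which forces $\lambda\le0$.
\end{itemize}
In every case
\begin{equation}\label{EL}
K\le D+\eps|g|,\qquad J^2\|Q_*\|_1\|D\|_1\le(1-\kappa_*)(1+J\eps)\le1-\kappa_*/2 .
\end{equation}

Let $E_\pm=(K-Q_*)_\pm$. Average \eqref{SL} over $z$, with $L=J^2K$ and $L_0=J^2Q_*$. Together with \eqref{EL} this gives
\[
E_+\le\eps|g|+J^2Q_**E_+*D .
\]
Integrating, we find $\|E_+\|_1\le2\eps/\kappa_*=2\eta/J$. If $J\int K=1$, then $\|E_-\|_1\le\|E_+\|_1$. Otherwise $D=C_\beta(J^2K)$ and $K\ge D-\eps|g|$. Exchanging $L$ and $L_0$ in \eqref{SL} then gives $E_-\le\eps|g|+J^2D*E_-*Q_*$. Either way, $\|E_-\|_1\le2\eta/J$.

Next we bound $q$. Since $D\le1-\E m^2$ and $Q_*(\tau)\ge1-2|\tau|$,
\[
\tfrac12(\E m^2)^2\le\int(Q_*-D)_+\le\|E_-\|_1+\eps\le3\eta/J .
\]
If $q>0$, Gaussian integration by parts gives $\E[zm]=J\sqrt q\int D\ge(1-J\eps)\sqrt q$. By the Cauchy-Schwarz inequality, $q\le4\E m^2\le10\sqrt{\eta/J}$.

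For $\eta=0$ these bounds identify the maximiser as $(Q_*,0)$. For $\eta>0$ they show that the maximum of \eqref{tilt} is at most
\[
\FF_J(Q_*,0)+\frac{J^2\eps}2\Bigl(\int gQ_*+\frac{4\eta\|g\|_\infty}J+10\sqrt{\frac\eta J}\Bigr).
\]
Applying this to $g$ and to $-g$ proves \eqref{stab}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{second}]
We combine a second moment bound with concentration, as in \cite{Ta}. Let $\mu=\mu_{J^2Q_*,0}$, $\chi_*=\int Q_*$ and $\Omega=\{\|S_N-Q_*\|\le\eps\}$. Set
\[
\widetilde\ZZ=\mu^{\otimes N}\bigl(\ind_\Omega\,e^{Y-NJ^2\|S_N\|^2/4}\bigr).
\]
Completing the square shows that, on $\Omega$, the weight of a configuration in $\ZZ_N$ is its weight in $\widetilde\ZZ$ multiplied by $\exp(\beta N\FF_J(Q_*,0)+NJ^2\|S_N-Q_*\|^2/4)$. By the law of large numbers $\E\widetilde\ZZ\to1$. Also $\E\widetilde\ZZ^2=I(J)$, where
\[
I(a)=\mu^{\otimes2N}\bigl(\ind_{\Omega\times\Omega}\,e^{Na^2\|R\|^2/2}\bigr).
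\]

Fix $a\in(J,1/\chi_*)$, and let $\Pi$ project $L^2(\T)$ onto the first $d$ Fourier modes. Since $\tr S_N=\tr Q_*=\beta$, the Cauchy-Schwarz inequality gives, on $\Omega\times\Omega$,
\[
\|R\|^2\le\|\Pi R\Pi\|^2+2\beta\bigl(\tr[(1-\Pi)Q_*]+\sqrt d\,\eps\bigr).
\]
Let $\Xi$ be a $d\times d$ standard Gaussian matrix on the range of $\Pi$. The Hubbard-Stratonovich identity reads
\[
e^{Na^2\|\Pi R\Pi\|^2/2}=\E_\Xi\exp\Bigl(\frac a{\sqrt N}\sum_i(\sigma_i,\Xi\Pi\sigma_i')\Bigr).
\]
We integrate over all $\sigma$ using \eqref{subg}. For $\sigma'\in\Omega$ the self-overlap of $\sigma'$ has operator norm at most $\chi_*+\eps$. For small $\eps$ the result is thus at most $(1-a^2\chi_*(\chi_*+\eps))^{-d^2/2}$. Choosing $d$ large and then $\eps$ small, we see that $\limsup_NN^{-1}\log I(a)\to0$ as $\eps\to0$.

By the Paley-Zygmund inequality, $\widetilde\ZZ\ge1/4$ with probability at least $e^{-No_\eps(1)}$. Gaussian concentration of $\log\ZZ_N$ then gives the first claim. Finally, for $\gamma>0$, the part of $\E\widetilde\ZZ^2$ coming from $\|R\|\ge\gamma$ is at most $e^{-N(a^2-J^2)\gamma^2/2}I(a)$. By Markov's inequality and the lower bound on $\ZZ_N$, the Gibbs weight of $(\Omega\times\Omega)\cap\{\|R\|\ge\gamma\}$ tends to zero when $\eps$ is small. This gives the second claim.
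\end{proof}

\section{Analysis of the Hessian}\label{S6}

\subsection{Main results and strategy}

From here on $J\le J_c$, so that $J\le1$ and $\chi(J)\le2$. Constants do not depend on $J$ in a left neighbourhood of $J_c$. The first two lemmata are consequences of \eqref{disc}.

\begin{lemma}\label{IR}
For real $\omega\ne0$ we have $\wh Q_J(\omega)\le4/\omega^2$ and $\Sigma_J(\omega)-\Sigma_J(0)\ge\omega^2/4$.
\end{lemma}

\begin{lemma}\label{edge}
For $J<J_c$ we have $J\wh Q_J(i\Delta(J))=1$. In particular $\Delta(J)>0$.
\end{lemma}

The central estimate is the following.

\begin{proposition}\label{self}
We have $Q_{J_c}(\tau)\le c(1+|\tau|)^{-2}$. There is a finite $\zeta$ such that
\[
\frac{\Sigma_J(\omega)-\Sigma_J(0)}{\omega^2}\to\zeta\quad\text{as }(\omega,J)\to(0,J_c),
\]
where $\omega\ne0$ is either real or equal to $i\Delta(J)$.
\end{proposition}

At $J_c$, each of the two terms that define $\Sigma_J$ has a kink at $\omega=0$, and we must show that the kinks cancel. No small parameter is available for an expansion. Instead we switch on the interaction in order of increasing range, in the spirit of the flow equations of \cite{Po}. When the bonds of length $r$ are added, the longer bonds responsible for the kink are still absent. For this reason the crude bound \eqref{rankone} is enough.

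\begin{proof}[Proof of Theorem \ref{hess}]
By Lemma \ref{IR}, $\zeta\ge1/4$. By \eqref{square} and Proposition \ref{self},
\begin{equation}\label{quad}
\frac{(1-J\wh Q_J(\omega))^2}{\wh Q_J(\omega)}=\frac{\kappa^2}\chi+(\zeta+o(1))\,\omega^2 .
\end{equation}
For real $\omega$, both $\wh Q_J(\omega)$ and $\chi$ tend to $1/J_c$. This gives \eqref{sqrt} with $b^2=\zeta/J_c$. In particular $\wh Q_{J_c}$ is not differentiable at zero, so $Q_{J_c}$ does not decay exponentially. Since $Q_J(\tau)\le e^{-\Delta(J)|\tau|}$, it follows that $\Delta(J)\to0$. We may thus take $\omega=i\Delta(J)$ in \eqref{quad}. The left-hand side then vanishes by Lemma \ref{edge}, and so $\kappa\sim b\Delta$.
\end{proof}

\subsection{Proof of Lemma \ref{IR} and Lemma \ref{edge}}

\begin{proof}[Proof of Lemma \ref{IR}]
Since $Q_J(\tau)\ge e^{-2|\tau|}$ with equality at zero, we have $\int u\,\rho_J(du)\le2$. This gives the first bound. Now regard $\wh Q_J$ and $\Sigma_J$ as functions of $s=\omega^2\in\mathbb C\setminus(-\infty,0]$. If $\Im s>0$, then $\Im\wh Q_J<0$, and by \eqref{disc}
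\[
\Im\Sigma_J=-\Im\wh Q_J\,\bigl(|\wh Q_J|^{-2}-J^2\bigr)\ge0 .
\]
So $\Sigma_J$ is a Pick function that is real on $(0,\infty)$. By the Nevanlinna representation, its derivative there is at least $\lim_{s\to\infty}\Sigma_J/s$. By the first bound this limit is at least $1/4$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{edge}]
Write $Q=Q_J$ and $\Delta=\Delta(J)$. By \eqref{disc} and monotone convergence, $J[Q]_\Delta\le1$. As $Q(\tau)\ge e^{-2|\tau|}$, this forces $\Delta<2$. Suppose that $J[Q]_\Delta=1-2\gamma$ with $\gamma>0$. Choose $r$ so large that $K_0=Q\ind_{[-r,r]}$ satisfies $[Q-K_0]_\Delta<\gamma^2/J$. Let $C_0=C(J^2K_0)\le Q$.

We claim that $[C_0]_a<\infty$ for some $a>\Delta$. Take $E=J^2K_0/n$, with $n$ so large that $[E]_2<J/2$. Assume that $j<n$ and that $[C(jE)]_a<\infty$ for some $a\in(\Delta,2)$, as is the case for $j=0$. Since $[C(jE)]_\Delta\le1/J$, we can decrease $a$, keeping $a>\Delta$, until $[C(jE)]_a\le2/J$. Then \eqref{series} gives $[C((j+1)E)]_a<\infty$. The claim follows by induction on $j$.

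By continuity in $a$, the hypotheses of Lemma \ref{pert} hold for some $a>\Delta$. Hence $[Q]_a<\infty$, which contradicts the definition of $\Delta$.
\end{proof}

\subsection{Proof of Proposition \ref{self}}

Let $L=J^2Q_J$ and $C^r=C(L^r)$. Set
\[
\Sigma^r=\frac1{\wh{C^r}}+\wh{L^r},\qquad
s_r=\frac{\Sigma^r(\omega)-\Sigma^r(0)}{\omega^2},\qquad
\ell_r=\frac{\wh{L^r}(0)-\wh{L^r}(\omega)}{\omega^2}\ge0 .
\]
We have $e^{-2|\tau|}\le C^r\le Q_J\le Q_{J_c}$. Therefore $1/2\le\wh{C^r}(\omega)\le4$ for all $r$, if $\omega$ is real and small. By Lemma \ref{edge} the same holds for $\omega=i\Delta(J)$ and $J\ge1/4$. Note that $s_0=1/4$. As $r\to\infty$, $s_r$ tends to the quotient in the proposition, which we call $s_\infty$.

Write $M_c=Q_{J_c}*Q_{J_c}$. By Proposition \ref{ident}, $Q_{J_c}$ decreases on $(0,\infty)$, and so
\begin{equation}\label{mono}
M_c(r)\le4Q_{J_c}(r/2),\qquad rQ_{J_c}(2r)\le c\bigl(\wh Q_{J_c}(0)-\wh Q_{J_c}(1/r)\bigr).
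\end{equation}
The second bound is obtained by restricting $\int(1-\cos(\tau/r))Q_{J_c}(\tau)\,d\tau$ to $[r,2r]$.

\step{Step 1: the flow.}
Let $\upsilon_r(\omega)=\int U_{L^r}(\tau,r)\cos(\omega\tau)\,d\tau$. By \eqref{der2}, for almost every $r$,
\[
\partial_r\wh{C^r}(\omega)=2L(r)\bigl(\wh{C^r}(\omega)^2\cos(\omega r)-\upsilon_r(\omega)\bigr).
\]
Since $\partial_r\wh{L^r}(\omega)=2L(r)\cos(\omega r)$, the cosines cancel in $\Sigma^r$, and
\[
\partial_r\Sigma^r(\omega)=2L(r)\,\upsilon_r(\omega)/\wh{C^r}(\omega)^2 .
\]
For real or imaginary $\omega$, the function $1-\cos(\omega\tau)$ has constant sign. So \eqref{rankone} gives
\[
\upsilon_r(0)\le cM_c(r),\qquad|\upsilon_r(\omega)-\upsilon_r(0)|\le e^8M_c(r)\,\bigl|\wh{C^r}(\omega)^2-\wh{C^r}(0)^2\bigr| .
\]
By the definition of $\Sigma^r$, we have $|\wh{C^r}(\omega)-\wh{C^r}(0)|\le c|\omega|^2(|s_r|+\ell_r)$. Altogether,
\begin{equation}\label{flow}
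|\partial_rs_r|\le cL(r)M_c(r)\bigl(|s_r|+\ell_r\bigr).
\end{equation}
As $LM_c\le2Q_{J_c}$ is integrable, Gronwall's lemma yields
\begin{equation}\label{gron}
\sup_r|s_r|\le c\Bigl(1+\int_0^\infty L(r)M_c(r)\ell_r\,dr\Bigr).
\end{equation}

\step{Step 2: bootstrap for real $\omega$.}
By \eqref{mono}, $rM_c(r)\le c$. From $1-\cos x\le|x|$ we get $\ell_r\le cr/|\omega|$. So \eqref{gron} gives $|s_\infty|\le c/|\omega|$. At $J=J_c$ we have $\Sigma_J(0)=2J$, and \eqref{square} turns this bound into
\[
\wh Q_{J_c}(0)-\wh Q_{J_c}(\omega)\le c|\omega|^{1/2}.
\]
By \eqref{mono}, both $Q_{J_c}(r)$ and $M_c(r)$ are then at most $c(1+r)^{-3/2}$. For all $J\le J_c$ it follows that $\ell_r\le\int_0^r\tau^2L(\tau)\,d\tau\le cr^{3/2}$. Hence
\begin{equation}\label{tail}
\int_{r_0}^\infty L(r)M_c(r)(1+\ell_r)\,dr\le c(1+r_0)^{-1/2}\quad\text{for all }r_0\ge0 .
\end{equation}
Now \eqref{gron} shows that $s_\infty$ is bounded. A second use of \eqref{square} and \eqref{mono} gives
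\begin{equation}\label{decay}
Q_{J_c}(r)+M_c(r)\le c(1+r)^{-2}.
\end{equation}

\step{Step 3: imaginary $\omega$.}
For $\omega=i\Delta$, \eqref{decay} gives $\ell_r\le e^{\Delta r}\int_0^r\tau^2L(\tau)\,d\tau\le cre^{\Delta r}$. By Lemma \ref{edge}, $\int L(r)e^{\Delta r}dr\le1$. So \eqref{tail} holds in this case too.

\step{Step 4: conclusion.}
By \eqref{flow}, \eqref{gron} and \eqref{tail}, $|s_\infty-s_r|\le c(1+r)^{-1/2}$ uniformly in $\omega$ and $J$. Fix $r$. As $J\uparrow J_c$, the functions $L^r$ and $C^r$ increase to their values at $J_c$. The limit of $L^r$ has compact support. The limit of $C^r$ has an exponential moment, by the induction in the proof of Lemma \ref{edge} with $0$ in place of $\Delta$. By dominated convergence,
\[
s_r=\frac{\wh{C^r}(0)-\wh{C^r}(\omega)}{\omega^2\,\wh{C^r}(0)\wh{C^r}(\omega)}-\ell_r
\]
has a limit as $(\omega,J)\to(0,J_c)$, and this limit is the same for real and imaginary $\omega$. By uniformity the same is true of $s_\infty$. \qed

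\section{Proof of Theorem \ref{log}}\label{S7}

For $J\le J_c$ write $Q=Q_J$, and let $M,U,V$ be the functions of Lemma \ref{tree} for the kernel $L_J=J^2Q_J$. A subscript $c$ refers to $J=J_c$. Put
\[
P=J^2V,\qquad v=J^2U1,\qquad\theta=1-J^2\chi^2=\kappa(2-\kappa).
\]
The kernel of $P$ is symmetric and non-negative, and $P1=1-\theta-v$. Thus $P$ describes a walk that is killed with probability $\theta$ at every step, and with a further probability $v(\tau)$ at the point $\tau$. By Lemma \ref{tree}, $v$ is positive near zero. For $J<J_c$, the probability of being killed in the first way is
\[
w=\theta\sum_{n\ge0}P^n1,\qquad0<w\le1 .
\]

\begin{lemma}\label{deriv}
The function $\kappa$ is locally Lipschitz on $(0,J_c)$, and almost everywhere
\[
-\kappa\kappa'=\frac{2(Q,w)}{2-\kappa}-\frac{\kappa(1-\kappa)}J .
\]
\end{lemma}

\begin{lemma}\label{escape}
As $J\uparrow J_c$, $(Q,w)\,|\log\kappa|$ converges to a limit $c_1\in(0,\infty)$.
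\end{lemma}

\begin{proof}[Proof of Theorem \ref{log}]
By the two lemmata, $-\kappa\kappa'|\log\kappa|\to c_1$. Integrating from $J$ to $J_c$ gives $\kappa^2|\log\kappa|\sim2c_1(J_c-J)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{deriv}]
Let $J'<J<J_c$, and let $\bar V$ be the average of $V_L$ over the segment from $L_{J'}$ to $L_J$. By \eqref{der1},
\[
L_J-L_{J'}=(J^2-J'^2)Q+J'^2\bar V(L_J-L_{J'}).
\]
The kernel of $\bar V$ lies between zero and $\frac12(M(\tau-\tau')+M(\tau+\tau'))$. So $J'^2\bar V$ has norm at most $1-\theta$ on $L^1$, and
\[
\frac{L_J-L_{J'}}{J-J'}=(J+J')\sum_{n\ge0}(J'^2\bar V)^nQ .
\]
This proves that $\int L_J=J(1-\kappa)$ is locally Lipschitz. As $J'\uparrow J$, the two-point and four-point functions converge, so $\bar V\to V$ pointwise. By dominated convergence and the symmetry of $P$, the left derivative of $J(1-\kappa)$ is $2J(Q,w)/\theta$. This is the stated formula.
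\end{proof}

\begin{proof}[Proof of Lemma \ref{escape}]
We use the potential kernel of the walk with steps $J^2M$, as in the classical theory of recurrent walks \cite{Sp}.

\step{Step 1: the potential kernel.}
Let $\GG=\sum_{n\ge1}(J^2M)^{*n}$, so that $\wh\GG=J^2\wh Q^2/(1-J^2\wh Q^2)$. By \eqref{square} and Lemma \ref{IR}, $1-J\wh Q\ge\frac12|\omega|\wh Q^{1/2}$. Hence
\begin{equation}\label{Ghat}
0\le\wh\GG(\omega)\le\frac{2\wh Q(\omega)^{3/2}}{|\omega|}\le\frac c{|\omega|(1+\omega^2)} .
\end{equation}
By \eqref{sqrt}, $\wh\GG(\omega)\sim\frac12(\kappa^2+b^2\omega^2)^{-1/2}$ as $(\omega,J)\to(0,J_c)$. Fourier inversion gives
\begin{equation}\label{G0}
\GG(0)\sim\frac{|\log\kappa|}{2\pi b}.
\end{equation}
Set $a(\tau)=\GG(0)-\GG(\tau)=\frac1{2\pi}\int(1-\cos\omega\tau)\wh\GG(\omega)\,d\omega$. By \eqref{Ghat}, $0\le a(\tau)\le c\log(2+|\tau|)$. Moreover $a$ converges pointwise to the function $a_c$ given by the same integral at $J_c$.

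\step{Step 2: a priori bounds.}
Let $t=(M,w)$, $\phi=w/t$ and $\psi=J^2U\phi$. By \eqref{rankone}, $0\le\psi\le cM_c$. The equation $w=\theta+Pw$ reads $\phi=\theta/t+J^2M*\phi-\psi$. Solving it in $L^\infty$ gives $\phi=1/t-\psi-\GG*\psi$, that is,
\begin{equation}\label{rep}
\phi=\alpha+a*\psi-\psi,\qquad\alpha=\frac1t-\GG(0)\int\psi .
\end{equation}
By \eqref{decay}, $|a*\psi-\psi|\le c\log(2+|\tau|)$. Pairing \eqref{rep} with $M$ and using $(M,\phi)=1$, we find that $|\alpha|\le c$. Therefore
\[
0\le\phi(\tau)\le c\log(2+|\tau|),\qquad1/t\le c|\log\kappa| .
\]
In particular $\theta/t\to0$.

\step{Step 3: limit points.}
From any sequence $J\uparrow J_c$, extract a subsequence along which $\alpha$ converges and $\phi/\log(2+|\tau|)$ converges in the weak-$*$ topology of $L^\infty$. The kernels $U$ converge pointwise to $U_c$ and are dominated by $e^8M_c(\tau)M_c(\tau')$. So $\psi$ converges pointwise, and by \eqref{rep} so does $\phi$. By dominated convergence the limits satisfy
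\begin{equation}\label{harm}
\phi_c=P_c\phi_c,\qquad\psi_c=J_c^2U_c\phi_c,\qquad\phi_c=\alpha_c+a_c*\psi_c-\psi_c ,
\end{equation}
together with $\phi_c\ge0$ and $(M_c,\phi_c)=1$. We have $\int\psi_c>0$. Otherwise $\psi_c=0$, so that $\phi_c$ is a positive constant, and then $\psi_c=\phi_cv_c$ is not zero.

\step{Step 4: uniqueness of the limit.}
Take two limit points, divide each by its value of $\int\psi_c$, and subtract. This gives a solution $(\tilde\phi,\tilde\psi,\tilde\alpha)$ of the linear system \eqref{harm} with $|\tilde\psi|\le cM_c$ and $(v_c,\tilde\phi)=\int\tilde\psi=0$. Since $\tilde\psi$ is even, its Fourier transform is bounded by $c(\wh M_c(0)-\wh M_c(\omega))\le c\min(|\omega|,1)$. By \eqref{Ghat}, the function $f=\tilde\phi-\tilde\alpha=a_c*\tilde\psi-\tilde\psi$ is then in $L^2$.

Since $P_c1=1-v_c$, we have $(1-P_c)f=-\tilde\alpha v_c$. Therefore
\[
-\tilde\alpha(v_c,f)=(v_c,f^2)+\frac12\iint P_c(\tau,\tau')\bigl(f(\tau)-f(\tau')\bigr)^2d\tau\,d\tau'\ge(v_c,f^2).
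\]
This says that $(v_c,f\tilde\phi)\le0$. Adding $\tilde\alpha(v_c,\tilde\phi)=0$ gives $(v_c,\tilde\phi^2)=0$. Hence $\|\tilde\psi\|_1\le(v_c,|\tilde\phi|)=0$. So $\tilde\phi$ is constant, and the constant is zero because $v_c$ is positive near the origin. The two limit points are thus proportional, and the normalisation $(M_c,\phi_c)=1$ makes them equal.

It follows that $\phi\to\phi_c$ as $J\uparrow J_c$. By \eqref{rep}, $t\,\GG(0)\to1/\int\psi_c$. With \eqref{G0} we conclude that
\[
(Q,w)\,|\log\kappa|=t\,|\log\kappa|\,(Q,\phi)\longrightarrow c_1=\frac{2\pi b\,(Q_{J_c},\phi_c)}{\int\psi_c}\in(0,\infty).\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{main}}\label{S8}

\subsection{The autocorrelation at the critical point}

In view of Proposition \ref{ident}, the existence statement only requires \eqref{limit} at $J_c$. Fix $J\in[1/4,J_c)$, and let $\beta$ be large. Let $S$ be a limit point of the self-overlap at coupling $J_c$. Write $S=K+q$ with $(K,q)\in\KK_J$, as in Section \ref{S5}. Then $K,q\le1$ and $\int K\le4$. So $\FF_{J'}(K,q)$ is Lipschitz in $J'\in[0,1]$, with a constant that does not depend on $\beta$. By Lemmata \ref{guerra} and \ref{second}, almost surely,
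\[
\FF_J(K,q)+c(J_c-J)\ge\FF_{J_c}(K,q)\ge\Phi(J_c)\ge\Phi(J)\ge\FF_J(Q_{J,\beta},0).
\]
Let $g$ be even, bounded and compactly supported, with $\|g\|_1\le1$. By \eqref{stab} and Proposition \ref{basic}(ii), for $0<\eta\le1/2$,
\[
\limsup_{\beta\to\infty}\limsup_{N\to\infty}\E\Bigl|\int g\,(G_{N,\beta,J_c}-Q_J)\Bigr|\le c(1+\|g\|_\infty)\sqrt\eta+\frac{c(J_c-J)}{\eta\,\kappa(J)} .
\]
By Theorem \ref{log}, $(J_c-J)/\kappa(J)\to0$. We let $J\uparrow J_c$ and then $\eta\downarrow0$. Since $G_{N,\beta,J_c}$ and $Q_{J_c}$ are even and $2$-Lipschitz, \eqref{limit} follows at $J_c$.

\subsection{The critical laws}

Let $\delta=J_c-J$. We have shown that $\kappa^2|\log\kappa|\sim2c_1\delta$. Hence $|\log\kappa|\sim\frac12|\log\delta|$ and $\kappa^2\sim4c_1\delta/|\log\delta|$. By Theorem \ref{hess}, item (ii) holds with $B=2\sqrt{c_1}/b$.

For (iii), take $\tau_n\to\infty$ and $J_n\to J_c$ with $J_n\le J_c$ and $\Delta(J_n)\tau_n\to x$. Then $\kappa(J_n)\tau_n\to bx$, where we use that $\Delta(J_c)=\kappa(J_c)=0$ if $J_n=J_c$. Let $f_n(t)=\tau_n^2Q_{J_n}(\tau_nt)$. By \eqref{sqrt}, for every real $\omega$,
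\[
\int(1-\cos\omega t)f_n(t)\,dt=\tau_n\bigl(\wh Q_{J_n}(0)-\wh Q_{J_n}(\omega/\tau_n)\bigr)\longrightarrow\frac b{J_c}\Bigl(\sqrt{x^2+\omega^2}-x\Bigr).
\]
The limit has the classical L\'evy-Khintchine representation
\[
\sqrt{x^2+\omega^2}-x=\int(1-\cos\omega t)\,\frac{\Theta(x|t|)}{\pi t^2}\,dt .
\]
When infinitely divisible laws converge weakly, their L\'evy measures converge vaguely away from the origin \cite[Theorem 8.7]{Sa}. So $f_n(t)\,dt$ converges vaguely on $(0,\infty)$ to $A\,\Theta(xt)t^{-2}dt$, with $A=b/(\pi J_c)$. Each $f_n$ is decreasing and the limit density is continuous, so the densities converge pointwise. At $t=1$ this is item (iii). Item (i) is the case $J_n=J_c$, $x=0$. \qed

\begin{thebibliography}{99}

\bibitem{AB} A.~Adhikari and C.~Brennecke. Free energy of the quantum Sherrington-Kirkpatrick spin-glass model with transverse field. \emph{J. Math. Phys.}, 61:083302, 2020.

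\bibitem{Ai} M.~Aizenman. Geometric analysis of $\varphi^4$ fields and Ising models. \emph{Comm. Math. Phys.}, 86:1--48, 1982.

\bibitem{ADC} M.~Aizenman and H.~Duminil-Copin. Marginal triviality of the scaling limits of critical 4D Ising and $\phi^4_4$ models. \emph{Ann. of Math.}, 194:163--235, 2021.

\bibitem{ADS} M.~Aizenman, H.~Duminil-Copin, and V.~Sidoravicius. Random currents and continuity of Ising model's spontaneous magnetization. \emph{Comm. Math. Phys.}, 334:719--742, 2015.

\bibitem{AR} J.~V. Alvarez and F.~Ritort. Relaxational behavior of the infinite-range Ising spin-glass in a transverse field. arXiv:cond-mat/9603012, 1996.

\bibitem{AM} A.~Andreanov and M.~M\"uller. Collective excitations and marginal stability of quantum Ising spin glasses. arXiv:1204.4156, 2012.

\bibitem{BM} A.~J. Bray and M.~A. Moore. Replica theory of quantum spin glasses. \emph{J. Phys. C}, 13:L655, 1980.

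\bibitem{Cr} N.~Crawford. Thermodynamics and universality for mean field quantum spin glasses. \emph{Comm. Math. Phys.}, 274:821--839, 2007.

\bibitem{Ga} V.~Gayrard. Emergence of near-TAP free energy functional in the SK model at high temperature. arXiv preprint, June 2023.

\bibitem{Gr} R.~Graham. Correlation inequalities for the truncated two-point function of an Ising ferromagnet. \emph{J. Stat. Phys.}, 29:177--183, 1982.

\bibitem{Gu} F.~Guerra. Sum rules for the free energy in the mean field spin glass model. \emph{Fields Inst. Commun.}, 30:161--170, 2001.

\bibitem{Le} J.~L. Lebowitz. GHS and other inequalities. \emph{Comm. Math. Phys.}, 35:87--92, 1974.

\bibitem{LMRW} H.~Leschke, C.~Manai, R.~Ruder, and S.~Warzel. Existence of replica-symmetry breaking in quantum glasses. \emph{Phys. Rev. Lett.}, 127:207204, 2021.

\bibitem{LRRS} H.~Leschke, S.~Rothlauf, R.~Ruder, and W.~Spitzer. The free energy of a quantum Sherrington-Kirkpatrick spin-glass model for weak disorder. \emph{J. Stat. Phys.}, 182:55, 2021.

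\bibitem{Li} E.~H. Lieb. A refinement of Simon's correlation inequality. \emph{Comm. Math. Phys.}, 77:127--135, 1980.

\bibitem{MW1} C.~Manai and S.~Warzel. A Parisi formula for quantum spin glasses. arXiv:2403.06155, 2024.

\bibitem{MW2} C.~Manai and S.~Warzel. The quantum Almeida-Thouless line in the self-overlap-corrected quantum Sherrington-Kirkpatrick model. arXiv:2605.19800, 2026.

\bibitem{MW3} C.~Manai and S.~Warzel. Correlation inequalities for transversal field models with application to quantum glasses. arXiv:2608.23177, 2026.

\bibitem{MH} J.~Miller and D.~A. Huse. Zero-temperature critical behavior of the infinite-range quantum Ising spin glass. \emph{Phys. Rev. Lett.}, 70:3147--3150, 1993.

\bibitem{Ne} C.~M. Newman. Gaussian correlation inequalities for ferromagnets. \emph{Z. Wahrsch. Verw. Gebiete}, 33:75--93, 1975.

\bibitem{Pl} T.~Plefka. Convergence condition of the TAP equation for the infinite-ranged Ising spin glass model. \emph{J. Phys. A}, 15:1971--1978, 1982.

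\bibitem{Po} J.~Polchinski. Renormalization and effective Lagrangians. \emph{Nuclear Phys. B}, 231:269--295, 1984.

\bibitem{RG} M.~J. Rozenberg and D.~R. Grempel. Dynamics of the Ising spin-glass model in a transverse field. arXiv:cond-mat/9802106, 1998.

\bibitem{Sa} K.~Sato. \emph{L\'evy processes and infinitely divisible distributions}. Cambridge University Press, 1999.

\bibitem{Si} B.~Simon. Correlation inequalities and the decay of correlations in ferromagnets. \emph{Comm. Math. Phys.}, 77:111--126, 1980.

\bibitem{Sp} F.~Spitzer. \emph{Principles of random walk}. Springer, second edition, 1976.

\bibitem{Ta} M.~Talagrand. \emph{Spin glasses: a challenge for mathematicians}. Springer, 2003.

\bibitem{Wi} D.~V. Widder. Necessary and sufficient conditions for the representation of a function by a doubly infinite Laplace integral. \emph{Bull. Amer. Math. Soc.}, 40:321--326, 1934.

\bibitem{YSR} J.~Ye, S.~Sachdev, and N.~Read. Solvable spin glass of quantum rotors. \emph{Phys. Rev. Lett.}, 70:4011--4014, 1993.

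\end{thebibliography}
\end{document}
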